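# A universality theorem for border bases in three variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** The border bases with $d$ basis monomials in $n$ variables fit together to form the Hilbert scheme of $d$ points in affine $n$-space. For $n\le2$ this scheme is paved by affine spaces. We prove that for $n=3$ its cohomology is already as complicated as that of arbitrary varieties. Every simple Hodge structure or Galois representation that occurs in the cohomology of a smooth projective variety over $\mathbb Q$ occurs, up to a Tate twist, in the cohomology of $\operatorname{Hilb}^d(\mathbb A^3)$ for all large $d$. In particular, this scheme has cohomology in odd degree and admits no affine paving. We also show that the schemes of bihomogeneous ideals in three variables generate a localization of the Grothendieck ring of schemes, and that their components have every stable birational type. The proof realizes planar incidence problems as torus-fixed loci, and then removes planarity by a construction in projective three-space.

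## 1. Introduction

A polynomial system with finitely many solutions can be stored as a monomial basis of its quotient ring together with a multiplication table. If the basis is an order ideal, that is, closed under taking factors, then the table is a border basis. Braun and Pokutta [BP] fix a zero-dimensional ideal $I$ and describe the set $\Lambda(I)$ of order ideals that can serve as such a basis. They show that this set is hard to optimize over when the number of variables grows.

We study the reverse problem: what do the ideals with prescribed order ideals look like, and how do these families fit together? We show that three variables are enough to make the answer universal.

### 1.1. Families of border bases

The border bases with a given order ideal form an affine scheme, the border basis scheme [KR, Ro]. These schemes cover the Hilbert scheme $\operatorname{Hilb}^d(\mathbb A^n)$ of all ideals of colength $d$.

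In two variables the picture is complete. The Hilbert scheme is smooth [Fo] and paved by affine spaces, so its cohomology is spanned by algebraic cycles [ES]. The homogeneous ideals with a given Hilbert function form a smooth irreducible scheme, for any grading [Ev, MS].

Cohomology is also simple at the other extreme. As $n\to\infty$, the Hilbert scheme acquires the homotopy type of a Grassmannian [HJNTY]. For $d\le8$ and all $n$, its class in the Grothendieck ring is a polynomial in the class of the affine line [GMMR].

### 1.2. Universality theorems

Mnëv [Mn] showed that configurations of points and lines encode arbitrary polynomial equations. Belkale and Brosnan [BB] derived that incidence schemes generate all varieties in a localized Grothendieck ring, and Vakil [Va] derived "Murphy's law" for many moduli spaces.

For Hilbert schemes of points, Erman [Er] proved Murphy's law for the loci of homogeneous ideals, and Jelisiejew [Je1] proved it up to retraction for the whole scheme in 16 variables. Farkas, Pandharipande and Sammartano [FPS] found irrational components in 12 or more variables.

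### 1.3. Three variables

Three variables are the borderline case, and much about it is unknown [Je2, Si]. There are reasons to expect it to be special. The scheme $\operatorname{Hilb}^d(\mathbb A^3)$ is the critical locus of a function, which restricts its singularities, and its virtual motive is a Laurent polynomial in a square root of the affine line [BBS]. In the other direction, De Clercq [DC] recently constructed commuting triples of matrices in characteristic $p$ that do not lift modulo $p^2$. We are not aware of an earlier example, in any number of variables, of a Hilbert scheme of points of affine space whose cohomology is not of Tate type.

### Our contribution

*Cohomology of the Hilbert scheme.* Let $X$ be a smooth projective variety over $\mathbb Q$ and let $n\ge3$. For all large $d$, every simple subquotient of $H^*(X)$ is a Tate twist of a subquotient of $H^*(\operatorname{Hilb}^d(\mathbb A^n))$ (Theorem 5.5). This holds for Hodge structures and for Galois representations, and the Galois version also holds over $\mathbb F_p$. The number of variables is optimal. So is the list of constituents, because the Hilbert scheme is itself defined over $\mathbb Q$. Consequently the Hilbert scheme has odd cohomology and no affine paving (Corollary 5.6). The varieties of ideals with prescribed $\Lambda(I)$ are universal in the same sense (Corollary 5.7).

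*Homogeneous border bases.* The schemes of bihomogeneous ideals in three variables generate the Grothendieck ring of schemes over $\mathbb Z$, after inverting the affine line and cyclotomic polynomials in it (Theorem 5.2). Their irreducible components have every stable birational type (Theorem 5.3), and some exist only in characteristic $p$.

*Crossings.* The lattice of monomials in three variables has two-dimensional layers. Our embedding therefore only reaches incidence problems whose graph is the intersection graph of connected sets in the plane. The main step is a planar incidence problem in $\mathbb P^3$ that lets two points cross without changing either (Proposition 4.2).

The other tools are classical: torus localization [Bo], von Staudt's constructions, and inclusion–exclusion in the manner of [BB]. Describing equivariant objects by families of subspaces goes back to Klyachko, and Payne [Pa] used it to prove universality for toric vector bundles. Crossover gadgets are a standard device for planar constraint problems. The result closest in spirit is the universality theorem of Kapovich and Millson [KM] for 3-manifold groups.

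### Outline

Section 2 fixes notation and recalls localization. Section 3 realizes planar incidence problems as Hilbert schemes, and Section 4 constructs the crossing. Section 5 proves the universality theorems. Section 6 lists what remains open.

## 2. Preliminaries

### 2.1. Order ideals and Hilbert schemes

An order ideal is *admissible* for an ideal $I\subseteq K[x_1,\dots,x_n]$ if its image is a basis of the quotient ring. We write $\Lambda(I)$ for the set of admissible order ideals.

The scheme $\operatorname{Hilb}^d(\mathbb A^n)$ is defined over $\mathbb Z$. Admissibility of a given order ideal is an open condition on it. Sending $I$ to its part of degree at most $d$ embeds the Hilbert scheme in a Grassmannian, equivariantly for the torus that scales the variables. The ideals supported at the origin form the projective *punctual* Hilbert scheme $\operatorname{Hilb}^d(\mathbb A^n,0)$.

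A grading of the polynomial ring by $\mathbb Z^m$ defines an action of $\mathbb G_m^m$. Its fixed locus in $\operatorname{Hilb}^d(\mathbb A^n)$ is the disjoint union of the multigraded Hilbert schemes $\mathcal H^h$ with $\sum_g h(g)=d$ [HS]. Here $\mathcal H^h$ parametrizes the homogeneous ideals whose quotient is locally free of rank $h(g)$ in each degree $g$.

**Definition 2.1.** A *bigraded Hilbert scheme of colength $d$* is a scheme $\mathcal H^h$ with $\sum_g h(g)=d$ for the ring $\mathbb Z[x,y,z]$, graded by
$$\deg x=(1,0),\qquad \deg y=(0,M+1),\qquad \deg z=(0,M)\tag{2.1}$$
for some integer $M\ge1$.

The ideals in such a scheme are supported at the origin.

### 2.2. Classes and constituents

We write $[Y]$ for the class of a separated scheme of finite type over $\mathbb Z$ in the Grothendieck ring. The defining relation is $[Y]=[Z]+[Y\setminus Z]$ for closed $Z\subseteq Y$. Put $\mathbb L=[\mathbb A^1]$. We use two standard rules.

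- The class of a Zariski-locally trivial fibration is the product of the classes of its base and fiber.
- If a morphism is bijective on $K$-points for every field $K$, then its source and target have the same class. Indeed, it is an isomorphism of reduced schemes over a dense open subset, and Noetherian induction applies.

Cohomology is taken in one of two settings.

- *Hodge:* $k=\mathbb Q$, and $H^*(Y)$ is the rational cohomology of $Y(\mathbb C)$ with its mixed Hodge structure.
- *Galois:* $k=\mathbb Q$ or $\mathbb F_p$, and $H^*(Y)=H^*(Y_{\bar k},\mathbb Q_\ell)$ with its Galois action, for a prime $\ell\neq\operatorname{char}k$.

A *constituent* of $Y$ is a simple subquotient of the compactly supported cohomology $H^*_c(Y)$, taken up to isomorphism and Tate twist. Let $\mathcal S(Y)$ be the set of constituents. We say that $Y$ is *of Tate type* if it has no constituent other than the trivial one. For closed $Z\subseteq Y$, the long exact sequence gives
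$$\mathcal S(Y)\subseteq\mathcal S(Z)\cup\mathcal S(Y\setminus Z).\tag{2.2}$$

**Lemma 2.2.** *Suppose that $\Phi(\mathbb L)[X]=\sum_iP_i(\mathbb L)[Y_i]$ for integer polynomials $\Phi\ne0$ and $P_i$. If $X_k$ is smooth and projective, then $\mathcal S(X)\subseteq\bigcup_i\mathcal S(Y_i)$.*

*Proof.* Apply the Euler characteristic $\sum_j(-1)^j[H^j_c]$. It takes values in the Grothendieck group of mixed Hodge structures or of Galois representations. This group is a free $\mathbb Z[\mathbb L^{\pm1}]$-module, with one basis element for each simple object up to Tate twist.

By purity, all Tate twists of a given simple object occur in $H^*(X)$ in degrees of the same parity. Each constituent of $X$ therefore has a nonzero coefficient on the left-hand side. Hence it occurs on the right-hand side. ∎

### 2.3. Torus actions

The following form of the localization theorem needs no smoothness. We include the standard proof to keep track of constituents.

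**Lemma 2.3.** *Let $Y$ be a locally closed subvariety of a projective space over $k$, stable under a diagonal action of $\mathbb G_m$, and let $F$ be its fixed locus. Then $\mathcal S(F)\subseteq\mathcal S(Y)$. Equality holds if $H^*_c(Y)$ vanishes in odd degrees.*

*Proof.* Let $m=\dim Y$ and $N=m+1$. For a stable subvariety $Z$ put
$$Z_N=\bigl(Z\times(\mathbb A^{N+1}\setminus0)\bigr)/\mathbb G_m .$$
The projection $Y_N\to\mathbb P^N$ is trivial over each standard affine cell. Thus $Y_N$ is stratified by the varieties $Y\times\mathbb A^j$ with $0\le j\le N$, and $\mathcal S(Y_N)\subseteq\mathcal S(Y)$ by (2.2).

Stratify $U=Y\setminus F$ according to which coordinates are nonzero. Each stratum $Z$ lies in a split torus, on which $\mathbb G_m$ acts through a nontrivial cocharacter. Hence $Z\cong B\times\mathbb G_m$ with $\dim B<m$, and the action is by a nonzero power $e$ on the second factor.

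Then $Z_N=B\times C$, where $C$ is the complement of the zero section in a line bundle of degree $\pm e$ on $\mathbb P^N$. The group $H^i_c(C)$ vanishes unless $i=1$ or $i=2N+2$. It follows that $H^i_c(U_N)=0$ for $2m\le i\le2N+1$, and so
$$H^i_c(Y_N)\cong H^i_c(F\times\mathbb P^N)\qquad(i=2m,\ 2m+1).\tag{2.3}$$
The two groups on the right contain a Tate twist of every $H_c^j(F)$. This proves the inclusion.

If $H^*_c(Y)$ vanishes in odd degrees, the long exact sequences for the strata $Y\times\mathbb A^j$ break into short ones. A Tate twist of every $H^j_c(Y)$ is then a subquotient of $H^{2m}_c(Y_N)$, and (2.3) gives the reverse inclusion. ∎

## 3. Incidence problems as Hilbert schemes

We call subspaces of $K^4$ of dimension 1, 2 and 3 *points*, *lines* and *planes*. Two subspaces are *incident* if one contains the other. Thus incident subspaces of equal dimension are equal. Over a general base, "subspace" means subbundle.

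**Definition 3.1.** An *incidence system* is a finite graph $\Gamma$ whose vertices $v$ carry labels $\delta(v)\in\{1,2,3\}$. The scheme $\operatorname{Inc}(\Gamma)$ parametrizes the families of subspaces $U_v\subseteq K^4$ with $\dim U_v=\delta(v)$ such that $U_v$ and $U_w$ are incident for every edge $vw$.

We call $\Gamma$ a *string system* if there are nonempty compact connected sets $R_v\subseteq\mathbb R^2$, its *strings*, such that distinct vertices are adjacent exactly when their strings meet.

For a set $\mathcal N$ of pairs of vertices, let $\operatorname{Inc}(\Gamma,\mathcal N)$ be the open subscheme where no pair in $\mathcal N$ is incident. Inclusion–exclusion gives
$$[\operatorname{Inc}(\Gamma,\mathcal N)]=\sum_{\mathcal N'\subseteq\mathcal N}(-1)^{|\mathcal N'|}\,[\operatorname{Inc}(\Gamma+\mathcal N')],\tag{3.1}$$
where $\Gamma+\mathcal N'$ has the pairs in $\mathcal N'$ as additional edges.

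### 3.1. Monotone families in a box

Consider the box
$$Q_M=\{(a,b,c)\in\mathbb Z^3: 0\le a<M,\ 0\le b<M,\ 0\le c\le M\},$$
ordered coordinatewise. For a monotone function $\rho\colon Q_M\to\{0,\dots,4\}$, let $\operatorname{Fl}(\rho)$ be the scheme of families of subspaces $U_\alpha\subseteq K^4$ such that $\dim U_\alpha=\rho(\alpha)$, and $U_\alpha\subseteq U_\beta$ whenever $\alpha\le\beta$.

**Lemma 3.2.** *For every sufficiently large $d$, the scheme $\operatorname{Fl}(\rho)$ is isomorphic over $\mathbb Z$ to a bigraded Hilbert scheme of colength $d$.*

*Proof.* Use the grading (2.1). The monomials $Y=y^M$ and $Z=z^{M+1}$ have the same degree. Every monomial is uniquely of the form $x^ay^bz^c\mu$, where $b<M$, $c\le M$, and $\mu$ is a monomial of some degree $j$ in $Y,Z$.

Its bidegree is $\bigl(a,\ (M+1)b+Mc+M(M+1)j\bigr)$. Reducing the second entry modulo $M$ and modulo $M+1$ shows that the bidegree determines $(a,b,c,j)$. The nonzero graded pieces are therefore
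$$x^ay^bz^c\,K[Y,Z]_j ,$$
of dimension $j+1$. For $e\ge0$, define
$$h(a,b,c,j)=\begin{cases}j+1&\text{if }a<M,\ j\le2,\\ 4-\rho(a,b,c)&\text{if }a<M,\ j=3,\\ 1&\text{if }M\le a<M+e,\ b=c=j=0,\\ 0&\text{otherwise.}\end{cases}$$

A graded subspace with these codimensions is zero in the first and third cases and is the whole piece in the fourth. In the second case it is $x^ay^bz^cU_{(a,b,c)}$, for a subspace $U_{(a,b,c)}$ of $K[Y,Z]_3\cong K^4$ of dimension $\rho(a,b,c)$.

The monomials in the fourth case span an ideal. Multiplying a piece of the second kind by a variable either moves to the next point of $Q_M$, acting as the identity on $K[Y,Z]_3$, or lands in the fourth case. Hence the subspace is an ideal exactly when the family $(U_\alpha)$ is monotone.

This argument is valid over any ring, so $\mathcal H^h\cong\operatorname{Fl}(\rho)$. Varying $e$ gives all large colengths. ∎

### 3.2. Drawing strings in a box

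**Proposition 3.3.** *Let $\Gamma$ be a string system. For every sufficiently large $d$, the scheme $\operatorname{Inc}(\Gamma)$ is isomorphic over $\mathbb Z$ to a bigraded Hilbert scheme of colength $d$.*

*Proof.* For $\alpha\in\mathbb Z^3$, let $|\alpha|$ be the sum of its coordinates. Project $\mathbb R^3$ orthogonally along $(1,1,1)$, and scale so that the unit vectors have images of length 1. The lattice points with $|\alpha|\in\{0,1\}$ project to the vertices of a tiling by regular hexagons. Two of them are comparable exactly when they are joined by an edge of the tiling.

Enlarge the drawing of $\Gamma$ until disjoint strings are more than 18 apart. Let $T_v$ be the set of lattice points with $|\alpha|\in\{0,1\}$ that project to a vertex of a closed hexagon meeting $R_v$. Since $R_v$ is connected, $T_v$ is connected through edges of the tiling. Put
$$\Sigma_v=T_v+\delta(v)\cdot(1,1,1).$$

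For $|\alpha|\le10$, let $N(\alpha)$ be the set of vertices $v$ such that $\sigma\le\alpha$ for some $\sigma\in\Sigma_v$. Such a $\sigma$ has $|\sigma|\ge3$, so the projection of $\alpha$ is within distance $7+2$ of $R_v$. Any two members of $N(\alpha)$ are therefore adjacent in $\Gamma$. Define
$$\rho(\alpha)=\begin{cases}\max\{\delta(v):v\in N(\alpha)\}&\text{if }|\alpha|\le10,\\4&\text{if }|\alpha|>10,\end{cases}$$
where the maximum of the empty set is 0. This function is monotone. It equals $\delta(v)$ on $\Sigma_v$, because a point of $\Sigma_w$ with $\delta(w)>\delta(v)$ has larger coordinate sum than every point of $\Sigma_v$. Restrict $\rho$ to a translate of a box $Q_M$ that contains all the $\Sigma_v$.

Given a point of $\operatorname{Inc}(\Gamma)$, put $U_\alpha=\sum_{v\in N(\alpha)}U_v$ for $|\alpha|\le10$, and $U_\alpha=K^4$ otherwise. The summands form a chain, so this is a point of $\operatorname{Fl}(\rho)$.

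Conversely, take a point of $\operatorname{Fl}(\rho)$. Comparable indices with the same value of $\rho$ carry equal subspaces. Hence $U_\alpha$ is constant on $\Sigma_v$, and we call its value $U_v$. For the same reason the $U_v$ determine all other $U_\alpha$. If $v$ and $w$ are adjacent, then $T_v\cap T_w\ne\emptyset$. Some points of $\Sigma_v$ and $\Sigma_w$ are then comparable, so $U_v$ and $U_w$ are incident.

These constructions are mutually inverse over any ring. Now apply Lemma 3.2. ∎

Not every graph is an intersection graph of strings. An example is $K_5$ with each edge subdivided once. The next section removes this restriction.

## 4. Crossing two strings

### 4.1. Passages

Let $p,p'$ be points and let $N'$ be a subspace. Let $X$ and $X''$ be subspaces of the same dimension $j$. A *passage from $X$ to $X''$ through $(p,N',p')$* is a triple of subspaces $(Y,X',Y')$ of dimensions $j+1,\ j,\ j+1$ such that
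$$X,\ p,\ X'\subseteq Y,\qquad X'\subseteq N',\qquad X',\ p',\ X''\subseteq Y' .$$
A passage can be drawn with strings. Draw $p,N',p'$ as parallel segments, and let a perpendicular path $X,Y,X',Y',X''$ cross them in its three middle pieces.

**Lemma 4.1.** *Let $N$ and $N'$ be hyperplanes of a subspace $T\subseteq K^4$, and let $p,p'$ be points of $T$ lying in neither. Let $\gamma\colon N\to N$ be the projection onto $N'$ along $p$, followed by the projection onto $N$ along $p'$.*

1. *For $X,X''\subseteq N$, a passage from $X$ to $X''$ through $(p,N',p')$ exists if and only if $X''=\gamma(X)$. It is then unique.*
2. *Suppose that some line contains $p$, $p'$ and a point $C\subseteq N\cap N'$. Then $\gamma(w)=w+\varphi(w)u$, where $u\in C$ and $\varphi$ is a linear form vanishing on $C$. Moreover, $\gamma$ is the identity exactly when $p=p'$ or $N=N'$.*

*Proof.* (1) The conditions successively force
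$$Y=X+p,\qquad X'=Y\cap N',\qquad Y'=X'+p',\qquad X''=Y'\cap N .$$

(2) Let $\psi$ and $\varphi$ be forms on $T$ with kernels $N$ and $N'$. Choose spanning vectors, also written $p$ and $p'$, and scale so that $\psi(p)=\psi(p')=\varphi(p)=1$. The two projections are
$$w\mapsto w-\varphi(w)p\mapsto w+\varphi(w)(p'-p).$$
The vector $u=p'-p$ lies on the given line and in $N$, hence in $C$. The remaining assertions follow from this formula. ∎

### 4.2. The crossing

We want a point $B$ to cross a point $A$ on the line $L$ that they span. A passage moves $B$ by a unipotent map $g$ of $L$ that fixes $A$, and a second passage can undo this. Between the two passages we recover $A$ as the unique fixed point of $g$. Recovering it conjugates $g$ by another unipotent map fixing $A$. This does no harm, because two such maps commute.

The drawing lies in the rectangle $[-3,19]\times[-4,11]$. The following table lists its named strings as polygonal paths.

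| String | Label | Path |
|---|---|---|
| $A$ | 1 | (−3,4), (1,4) |
| $B$ | 1 | (2,11), (2,7) |
| $A'$ | 1 | (11,11), (11,7), together with (11,9), (4,9), (4,7) |
| $B'$ | 1 | (16,11), (16,7) |
| $A''$ | 1 | (4,1), (4,−2), (11,−2), (11,−1) |
| $B''$ | 1 | (2,1), (2,−3), (16,−3), (16,1) |
| $L$ | 2 | (4,−2), (−2,−2), (−2,10), (17,10) |
| $W$ | 3 | (7,2), (7,10), (15,10), (15,2) |
| $E$ | 2 | (0,2), (0,6) |
| $e_1$ | 1 | (0,6), (8,6) |
| $V_1$ | 2 | (1,4), (8,4) |
| $e_1'$ | 1 | (0,2), (8,2) |
| $e_2$ | 1 | (14,6), (17,6) |
| $V_2$ | 2 | (14,4), (17,4) |
| $e_2'$ | 1 | (14,2), (17,2) |
| $f$ | 1 | (9,−1), (9,8) |
| $H$ | 3 | (11,1), (11,7) |
| $f'$ | 1 | (13,−1), (13,8) |
| $F$ | 2 | (9,8), (13,8) |
| $F'$ | 2 | (9,−1), (13,−1) |

There are also six unnamed triples of strings.

- On each vertical line with first coordinate 2, 4 or 16, take the segments $[5,7]$, $[3,5]$, $[1,3]$, with labels $2,1,2$.
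- On each horizontal line with second coordinate 6, 4 or 2, take the segments $[8,10]$, $[10,12]$, $[12,14]$. Their labels are $3,2,3$ at height 4 and $2,1,2$ at the other two heights.

```
               B                          A'             B'
   +-----------+--------------+===========+===========+--+--- L
   |           |     +--------+-----------+           |  |
   |           |     |       W|     +--F--+-----+    W|  |
   |           o     o        |    f|     o   f'|     |  o
   |     +-e1--+-----+--------+--o--+--o--+--o--+--o--+--+--- e2
   |    E|     o     o        |     |    H|     |     |  o
A--+-----+--o--+-V1--+--------+--o--+--o--+--o--+--o--+--+--- V2
   |     |     o     o        |     |     |     |     |  o
   |     +-e1'-+-----+--------+--o--+--o--+--o--+--o--+--+--- e2'
   |           o     o              |     |     |        o
   |           |     |              |           |        |
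   |           |     |              +--F'-+-----+        |
   +-----------+-----o---------A''--------+              |
               +-------------------B''-------------------+
```

*Figure 4.1. The crossing. At each "o" one string ends and another begins. The strings $L$ and $W$ overlap along "=".*

The only strings that reach the boundary of the rectangle are $A,B,A',B'$, in this cyclic order. The intersections of the strings impose exactly the following conditions.

- **(a)** $A,B,A',B',A'',B''\subseteq L\subseteq W$. Also $A'\subseteq W$, and $e_i,V_i,e_i'\subseteq W$ for $i=1,2$.
- **(b)** $A,e_1,e_1'\subseteq E$ and $A\subseteq V_1$.
- **(c)** $A',f,f'\subseteq F$, $\ A'',f,f'\subseteq F'$, and $A'\subseteq H$.
- **(d)** The vertical triples are passages from $B$ to $B''$ and from $A'$ to $A''$ through $(e_1,V_1,e_1')$, and from $B'$ to $B''$ through $(e_2,V_2,e_2')$.
- **(e)** The horizontal triples are passages from $e_1$ to $e_2$, from $V_1$ to $V_2$, and from $e_1'$ to $e_2'$, all through $(f,H,f')$.

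We also impose eleven non-incidences. For each one, the next table gives an arc joining the two strings concerned. These arcs are pairwise disjoint, and each meets only the two strings that it joins.

| Condition | Arc |
|---|---|
| $A\ne B$ | (−1,4), (−1,8), (2,8) |
| $e_1\not\subseteq L$ | (3,6), (3,10) |
| $e_1'\not\subseteq L$ | (3,2), (3,−2) |
| $e_1\not\subseteq V_1$ | (5,6), (5,4) |
| $e_1'\not\subseteq V_1$ | (6,2), (6,4) |
| $f\not\subseteq W$ | (9,7), (7,7) |
| $f'\not\subseteq W$ | (13,7), (15,7) |
| $f\not\subseteq H$ | (9,5), (11,5) |
| $f'\not\subseteq H$ | (13,3), (11,3) |
| $f\ne f'$ | (9,0), (13,0) |
| $B'\ne B''$ | (16,8), (18,8), (18,0), (16,0) |

**Proposition 4.2.** *Over any field, four points $A,B,A',B'$ extend to a solution of (a)–(e) and the eleven non-incidences if and only if*
$$A=A',\qquad B=B',\qquad A\ne B .$$
*The extensions are parametrized, over the scheme of pairs $A\neq B$, by a tower of Zariski-locally trivial fibrations with fibers*
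$$\mathbb P^1,\quad\mathbb A^2,\quad\mathbb G_m,\quad\mathbb G_m,\quad\mathbb A^3,\quad\mathbb G_m,\quad\mathbb A^2 .$$
*The parametrization is a morphism that is bijective on points over every field.*

*Proof.* Take a solution. Then $L=A+B$ and $W=L+e_1$.

Apply Lemma 4.1 to the hyperplanes $W,H$ of $K^4$ and the points $f,f'$. By (c) we obtain a map
$$\gamma\colon W\to W,\qquad\gamma(w)=w+\varphi(w)u,\qquad u\in A',\quad\varphi(A')=0 .$$
It is invertible, and it preserves $L$ because $A'\subseteq L$. Condition (e) says that
$$(e_2,V_2,e_2')=\gamma(e_1,V_1,e_1').$$
In particular, $e_2$ and $e_2'$ lie in neither $L$ nor $V_2$. Since $f\ne f'$, we have $F=F'$. This line meets $W$ in a single point, so $A''=A'$.

Next apply Lemma 4.1 to the hyperplanes $L,V_i$ of $W$ and the points $e_i,e_i'$. We obtain maps $g_1,g_2\colon L\to L$ with $g_2=\gamma g_1\gamma^{-1}$. By (b), the map $g_1$ is unipotent and fixes $A$. Condition (d) says that
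$$g_1(A')=A''=A',\qquad g_1(B)=B''=g_2(B').$$

Since $B'\ne B''$, the map $g_2$ is not the identity, and so neither is $g_1$. A nontrivial unipotent map of the two-dimensional space $L$ has exactly one fixed point. Hence $A'=A$.

Now $g_1$ and $\gamma|_L$ are both unipotent maps of $L$ fixing $A$, so they commute. Thus $g_2=g_1$, and therefore $B'=B$.

Conversely, suppose that $A=A'\ne B=B'$. By the above and Lemma 4.1(2), every solution arises from the following successive choices.

1. A plane $W\supseteq L$. These form a $\mathbb P^1$.
2. A point $e_1$ of $W$ outside $L$. These form an $\mathbb A^2$, and $E=A+e_1$.
3. A point $e_1'$ of $E$ other than $A$ and $e_1$. These form a $\mathbb G_m$.
4. A line $V_1\subseteq W$ through $A$, other than $E$ and $L$. These form a $\mathbb G_m$.
5. A point $f$ outside $W$. These form an $\mathbb A^3$, and $F=F'=A+f$.
6. A point $f'$ of $F$ other than $A$ and $f$. These form a $\mathbb G_m$.
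7. A plane $H$ through $A$ that does not contain $f$. These form an $\mathbb A^2$.

Given such choices, put $A''=A$ and $B''=g_1(B)$, and define $e_2,V_2,e_2'$ by applying $\gamma$. Then $g_2=g_1\ne\operatorname{id}$, so $B''\ne B'$. By Lemma 4.1(1) all six passages exist and are unique. Every other condition holds by construction.

All remaining subspaces were obtained from sums and intersections of constant dimension. They therefore depend regularly on the choices. ∎

The class of the fiber in Proposition 4.2 is
$$\kappa=\mathbb L^7(\mathbb L+1)(\mathbb L-1)^3 .$$

### 4.3. Removing crossings

Call an incidence system *bipartite* if every edge joins a vertex labelled 1 to a vertex labelled 2 or 3. Let $\Gamma$ be such a system.

Draw the vertices labelled 2 or 3 as disjoint closed disks. Draw each vertex labelled 1 as a polygonal tree that touches exactly the disks of its neighbors. In general position, distinct trees meet only in finitely many transversal double crossings, away from the disks. Let $\mathcal C$ be the set of these crossings.

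For $D\subseteq\mathcal C$, let $\operatorname{Inc}(\Gamma)_D$ be the locally closed subscheme where the two points meeting at a crossing are distinct if the crossing is in $D$, and equal otherwise. These subschemes partition $\operatorname{Inc}(\Gamma)$.

Replace a small neighborhood of each crossing in $D$ by a copy of Figure 4.1. One tree is attached to $A,A'$ and the other to $B,B'$. Each connected piece into which a tree is cut becomes a separate string. Let $\Gamma_D$ be the resulting string system, and let $\mathcal N_D$ consist of the eleven non-incidences from each copy.

**Proposition 4.3.** *There is a morphism*
$$T_D\longrightarrow\operatorname{Inc}(\Gamma_D,\mathcal N_D)$$
*that is bijective on points over every field. Here $T_D$ is the tower over $\operatorname{Inc}(\Gamma)_D$ obtained by applying Proposition 4.2 once for each crossing in $D$. Moreover, $\kappa^{|\mathcal C|}[\operatorname{Inc}(\Gamma)]$ is a $\mathbb Z[\mathbb L]$-linear combination of classes $[\operatorname{Inc}(\Gamma')]$ of string systems $\Gamma'$.*

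*Proof.* By Proposition 4.2, in any solution over a field all pieces of a tree carry the same point, and the two points at a crossing in $D$ are distinct. At a crossing outside $D$, two strings labelled 1 meet, so their points are equal. The contacts with the disks impose the edges of $\Gamma$. The rest of the solution consists of an independent extension in each copy of the figure. This proves the first assertion.

Taking classes and summing over $D$ gives
$$\kappa^{|\mathcal C|}[\operatorname{Inc}(\Gamma)]=\sum_{D\subseteq\mathcal C}\kappa^{|\mathcal C|-|D|}\,[\operatorname{Inc}(\Gamma_D,\mathcal N_D)] .$$
Expand each term by (3.1). Every graph $\Gamma_D+\mathcal N'$ with $\mathcal N'\subseteq\mathcal N_D$ is a string system: for each pair in $\mathcal N'$, add its arc to one of the two strings that it joins. ∎

## 5. Universality

### 5.1. Encoding equations

Let $\mathcal F$ be the scheme of ordered quadruples of coplanar points in $\mathbb P^3$ with no three collinear. Choosing the points one at a time shows that $\mathcal F$ is a tower of Zariski-locally trivial fibrations with rational fibers, and that
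$$[\mathcal F]=(\mathbb L^3+\mathbb L^2+\mathbb L+1)(\mathbb L^3+\mathbb L^2+\mathbb L)(\mathbb L^3+\mathbb L^2)(\mathbb L-1)^2 .$$
The next lemma is von Staudt's construction.

**Lemma 5.1.** *Let $X$ be an affine scheme of finite type over $\mathbb Z$. There are a bipartite system $\Gamma$, a set $\mathcal N$ of point–line pairs, and a morphism $\mathcal F\times X\to\operatorname{Inc}(\Gamma,\mathcal N)$ that is bijective on points over every field.*

*Proof.* After introducing auxiliary variables, we may assume that $X$ is defined in variables $t_0,\dots,t_m$ by $t_0=0$, $t_1=1$, and equations of the form $t_i=t_jt_k+t_l$.

Begin with a plane containing four points $O,P,Q,U$, and with lines $\ell_\infty\supseteq P,Q$, $\ \ell_x\supseteq O,P$ and $\ell_y\supseteq O,Q$. Require that $O$ is not on $\ell_\infty$, that $Q$ is not on $\ell_x$, and that $U$ is on none of the three lines.

The four points then form an element of $\mathcal F$. They determine affine coordinates on their plane in which $O=(0,0)$, $U=(1,1)$, and $P,Q$ are the horizontal and vertical points at infinity.

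Add the line $OU$. For each $i\ge2$, add a point on $OU$ that is required not to lie on $\ell_\infty$. This point is $(t_i,t_i)$ for a unique scalar $t_i$. For $i=0,1$ use $O$ and $U$. Now add the following vertices, with the incidences that define them.

- The vertical and horizontal lines through each $(t_i,t_i)$, obtained by joining it to $Q$ and to $P$.
- Their intersections $(t_i,t_j)$.
- The line through $O$ and $(1,t_j)$, and its intersection $s_j$ with $\ell_\infty$.
- For each equation $t_i=t_jt_k+t_l$, the line through $(0,t_l)$ and $s_j$.

Each new vertex is the join of two distinct points or the intersection of two distinct coplanar lines. It therefore exists and is unique, for all values of the $t_i$.

The last line has slope $t_j$ and intercept $t_l$. Requiring it to contain $(t_k,t_i)$ imposes exactly the given equation. ∎

### 5.2. Homogeneous border bases

**Theorem 5.2.** *Let $X$ be a separated scheme of finite type over $\mathbb Z$. For every sufficiently large $d$ there are bigraded Hilbert schemes $\mathcal H_1,\dots,\mathcal H_s$ of colength $d$ in three variables, and integer polynomials $\Phi,P_1,\dots,P_s$, such that*
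$$\Phi(\mathbb L)\,[X]=\sum_{i=1}^sP_i(\mathbb L)\,[\mathcal H_i].$$
*The polynomial $\Phi$ is a product of cyclotomic polynomials and a power of the variable. In particular, for every prime power $q$,*
$$\#X(\mathbb F_q)=\frac1{\Phi(q)}\sum_{i=1}^sP_i(q)\,\#\mathcal H_i(\mathbb F_q).$$

*Proof.* By stratifying $X$ and passing to a common multiple of the polynomials $\Phi$, we may assume that $X$ is affine.

By Lemma 5.1 and (3.1), the class $[\mathcal F][X]$ is an integer combination of classes of bipartite systems. By Proposition 4.3, multiplying it by a power of $\kappa$ gives a $\mathbb Z[\mathbb L]$-linear combination of finitely many classes of string systems. By Proposition 3.3, all of these are classes of bigraded Hilbert schemes of colength $d$, once $d$ is large. Both $[\mathcal F]$ and $\kappa$ have the stated form. ∎

**Theorem 5.3.** *Let $X$ be an integral scheme of finite type over $\mathbb Z$. Some bigraded Hilbert scheme in three variables has an irreducible component that, with its reduced structure, is birational to $X\times\mathbb A^m$ for some $m$.*

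*Proof.* We may assume that $X$ is affine. Take $\Gamma$ and $\mathcal N$ from Lemma 5.1, and draw $\Gamma$ as in Section 4.3.

Let $D$ be the set of crossings at which the two points differ over the generic point of the integral scheme $\mathcal F\times X$. At the other crossings they agree on all of $\mathcal F\times X$. Let $\Omega\subseteq\mathcal F\times X$ be the dense open subset where they differ at every crossing in $D$.

Let $Y$ be the open subscheme of $\operatorname{Inc}(\Gamma_D,\mathcal N_D)$ on which the non-incidences $\mathcal N$ also hold, using any one piece of each tree. Let $T$ be the pullback of the tower $T_D$ to $\Omega$. Then $T$ is integral and birational to $X\times\mathbb A^m$ for some $m$.

By Lemma 5.1 and Proposition 4.3, the morphism $T\to Y$ is bijective on points over every field. Hence $Y$ is irreducible, and $Y_{\mathrm{red}}$ has the same function field as $T$. Since $Y$ is open in $\operatorname{Inc}(\Gamma_D)$, its closure is an irreducible component. Proposition 3.3 completes the proof. ∎

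**Corollary 5.4.** *For every prime $p$ there is an ideal of finite colength in $\mathbb F_p[x,y,z]$, homogeneous for a grading (2.1), that has no flat homogeneous lift to a local domain of characteristic zero.*

*Proof.* Take $X=\operatorname{Spec}\mathbb F_p$ in the preceding proof. All frames are projectively equivalent, so $\Omega=\mathcal F\times X$. This scheme and all fibers of the tower have $\mathbb F_p$-points, so $Y$ has one as well.

A lift of that point to a local domain would factor through the open subscheme $Y$. But every point of $Y$ has characteristic $p$. ∎

### 5.3. Cohomology of the Hilbert scheme

**Theorem 5.5.** *In either setting of Section 2.2, let $X$ be a smooth projective variety over $k$. There is a number $d_0$ with the following property. For all $n\ge3$ and $d\ge d_0$, every simple subquotient of $H^*(X)$ is a Tate twist of a subquotient of each of*
$$H^*\bigl(\operatorname{Hilb}^d(\mathbb A^n)\bigr),\qquad H^*_c\bigl(\operatorname{Hilb}^d(\mathbb A^n)\bigr),\qquad H^*\bigl(\operatorname{Hilb}^d(\mathbb A^n,0)\bigr).$$

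*Proof.* Apply Theorem 5.2 to a model of $X$ over $\mathbb Z$. By Lemma 2.2, for all large $d$, every constituent of $X$ is a constituent of some bigraded Hilbert scheme $\mathcal H$ of colength $d$.

Let $Y_n$ denote either $\operatorname{Hilb}^d(\mathbb A^n)$ or $\operatorname{Hilb}^d(\mathbb A^n,0)$. The variety $\mathcal H$ is open and closed in the fixed locus of a two-dimensional torus on $Y_3$. Applying Lemma 2.3 to the two factors of this torus in turn gives $\mathcal S(\mathcal H)\subseteq\mathcal S(Y_3)$.

For $n>3$, let $\mathbb G_m$ scale the last $n-3$ variables. The fixed ideals whose quotient is concentrated in degree zero form an open and closed part of the fixed locus, and this part is $Y_3$. Hence $\mathcal S(Y_3)\subseteq\mathcal S(Y_n)$. This proves the assertion for the second and third groups, since the punctual Hilbert scheme is projective.

Finally, the first and third groups are isomorphic by restriction. Indeed, the Hilbert–Chow morphism to $\operatorname{Sym}^d\mathbb A^n$ is proper and equivariant for scaling, and scaling contracts $\operatorname{Sym}^d\mathbb A^n$ to its vertex. By the contraction principle (see [Sp]), the cohomology of the total space equals that of the fiber over the vertex. ∎

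The theorem applies to varieties over number fields, viewed as varieties over $\mathbb Q$. By resolution of singularities and (2.2), every constituent of a variety over $\mathbb Q$ is a constituent of a smooth projective one. Thus in characteristic zero, the constituents of the schemes $\operatorname{Hilb}^d(\mathbb A^3)$ are exactly the constituents of all varieties over $\mathbb Q$.

**Corollary 5.6.** *Let $n\ge3$, and let $Y$ be $\operatorname{Hilb}^d(\mathbb A^n)$ or $\operatorname{Hilb}^d(\mathbb A^n,0)$ over $\mathbb C$.*

1. *For each $m\ge0$ and all large $d$, the cohomology of $Y$ has a nonzero Hodge number $h^{p,q}$ with $p-q=m$.*
2. *For all large $d$, the variety $Y$ has no paving by affine spaces, and its rational cohomology is not generated by Chern classes of algebraic vector bundles.*
3. *For all large $d$, the variety $Y$ has nonzero rational cohomology in some odd degree.*

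*Proof.* For (1), apply Theorem 5.5 to the $m$-th power of an elliptic curve over $\mathbb Q$.

For (2), an affine paving would make $H_c^*(Y)$ of Tate type, and generation by Chern classes would do the same for $H^*(Y)$. Both are excluded by Theorem 5.5 for an elliptic curve.

For (3), it suffices to treat the punctual scheme, which has the same cohomology. A general one-parameter subgroup of the diagonal torus fixes only the finitely many monomial ideals. If the odd cohomology vanished, the equality in Lemma 2.3 would show that $Y$ is of Tate type. This contradicts (1). ∎

We return to the question of which ideals have prescribed order ideals.

**Corollary 5.7.** *Let $X$ be smooth and projective over $k$, and let $d$ be large. Every constituent of $X$ is a constituent of the variety*
$$\{I\in\operatorname{Hilb}^d(\mathbb A^3):\Lambda(I)=\Lambda\}$$
*for some set $\Lambda$ of order ideals. For any fixed term ordering, it is also a constituent of the variety of ideals with some prescribed initial ideal.*

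*Proof.* List the finitely many possible sets $\Lambda$ by decreasing size. Since admissibility is an open condition, each stratum is open in the complement of the preceding strata. Now use Theorem 5.5 and (2.2).

For the second assertion, write each order ideal as an increasing list in the term ordering, and compare these lists lexicographically. The standard monomials of $I$ form the first admissible order ideal. Again each stratum is open in the complement of the preceding ones, and the same argument applies. ∎

## 6. Concluding remarks

We showed that the spaces of border bases pass from affine pavings in two variables to universal cohomology in three. For example, the first cohomology of every elliptic curve over $\mathbb Q$ occurs in the cohomology of $\operatorname{Hilb}^d(\mathbb A^3)$ for all large $d$.

Two stronger statements are not proved here. First, constituents may cancel in the Euler characteristic. Theorem 5.2 shows that the number of *bihomogeneous* ideals with a given Hilbert function is in general not a polynomial in $q$. We do not know whether the same is true of the number of all ideals of colength $d$ in $\mathbb F_q[x,y,z]$.

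Second, Theorem 5.3 and Corollary 5.4 concern homogeneous deformations. They do not give an irrational component of the whole scheme $\operatorname{Hilb}^d(\mathbb A^3)$, nor an ideal that fails to lift to characteristic zero inhomogeneously.

Our construction also makes no attempt to keep $d$ small. It would be interesting to find the first colength at which odd cohomology appears.
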